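\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\fg}{\mathfrak g}\newcommand{\fe}{\mathfrak e}\newcommand{\fa}{\mathfrak a}
\newcommand{\sfc}{\mathsf c}\newcommand{\sfd}{\mathsf d}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

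\title[RBSOs with fixed block size]{Absolutely continuous spectrum for random block Schr\"odinger operators with fixed block size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the block Anderson, Anderson orbital and Wegner orbital models $H=V+\lambda\Psi$, where $V$ consists of independent $W^d\times W^d$ GUE blocks. Let $\Lambda_\Psi$ be the Hilbert--Schmidt size of the hopping between adjacent blocks. For every $d\ge3$, every large but \emph{fixed} $W$, and $(\log W)^{500}/\Lambda_\Psi\le\lambda\le\lambda_0$, we prove that the operator on $\Z^d$ almost surely has purely absolutely continuous spectrum in the bulk. Localization is known for $\lambda\le c/\Lambda_\Psi$, so this locates the Anderson transition in infinite volume up to a power of $\log W$. Earlier delocalization theorems for these models in $d\ge3$ required $W$ to grow like a power of the system size. On a torus with $N$ sites we also prove complete delocalization of all bulk eigenvectors when $\lambda\Lambda_\Psi\ge(\log N)^{500}$.
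\end{abstract}

\maketitle

\section{Introduction}

The Anderson model \cite{And} describes a quantum particle hopping on $\Z^d$ in an i.i.d.\ random potential. Its eigenfunctions are exponentially localized at strong disorder \cite{FS,AM}. For $d\ge3$ and weak disorder, the bulk spectrum is expected to be absolutely continuous. This has long been known on trees \cite{Kl}. On $\Z^d$, a recent preprint of OpenAI \cite{OAI} gives a proof for uniformly distributed potentials, at weak disorder and in an energy interval near the edge of the band.

In a \emph{random block Schr\"odinger operator} (RBSO), the potential is a block diagonal random matrix with blocks of side $W$, and neighboring blocks are coupled with strength $\lambda$. This class contains Wegner's orbital model \cite{Weg}, which is a random band matrix of band width $W$. Band matrices in $d\ge3$ are conjectured to be delocalized as soon as $W$ exceeds a constant.

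Localization of RBSOs at small $\lambda$ was proved in \cite{PSSS}. Yang and Yin \cite{YY} proved delocalization, quantum unique ergodicity and quantum diffusion on a torus, assuming that $d\ge7$, that $W$ is at least a small power of the system size, and that $\lambda\ge W^{d/4+\varepsilon}/\Lambda_\Psi$, with $\Lambda_\Psi$ as in \eqref{Lambda} below. They conjectured that the true threshold is $\lambda\asymp1/\Lambda_\Psi$, and raised the problem of constant $W$. Building on \cite{YauYin}, Dubova, Yang, Yau and Yin \cite{DYYY} reached all $d\ge3$ and $\lambda\ge W^{\varepsilon}/\Lambda_\Psi$ for the two orbital models, still with $W$ a power of the system size. For $d\le2$, see \cite{TYY}. Lai and Yang \cite{LY} treated band matrices in $d=2$ with polylogarithmic $W$, and proposed the analogous extension in $d\ge3$ as future work. Fu \cite{Fu} allows fixed blocks in the limit $\lambda\to\infty$, up to times polynomial in $\lambda$. In this paper we remove every relation between $W$ and the volume.

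\subsection{The model}
Divide the lattice into cubes of side $W$, label the cubes by \emph{sites} $x\in\Z^d$, and put $n=W^d$. The Hilbert space becomes $\ell^2(\Z^d;\C^n)$. We write $P_x$ for the projection onto site $x$, $Y_{xy}$ for the $n\times n$ blocks of an operator $Y$, and $x\sim y$ for neighboring sites. The Hilbert--Schmidt norm is $|Y|$ and the operator norm is $\|Y\|$.

\begin{definition}[RBSOs \cite{YY}]\label{def:model}
Let $V$ be block diagonal with i.i.d.\ GUE blocks whose entries have variance $1/n$. Let $H=V+\lambda\Psi$, where $\Psi$ is one of the following.
\begin{itemize}
\item[(i)] \textbf{Block Anderson model.} $\Psi$ is the adjacency matrix of the underlying lattice.
\item[(ii)] \textbf{Anderson orbital model.} $\Psi_{xy}=\mathbf 1(x\sim y)I_n$.
\item[(iii)] \textbf{Wegner orbital model.} The blocks $\Psi_{xy}=\Psi_{yx}^*$, $x\sim y$, are otherwise independent complex Ginibre matrices with entry variance $1/n$, independent of $V$. All other blocks vanish.
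\end{itemize}
\end{definition}

On $\Z^d$ the hopping grows at most logarithmically, so $H$ is almost surely essentially self-adjoint on finitely supported vectors. We also consider $H$ on $\T=(\Z/L\Z)^d$, $L\ge3$, where it has dimension $N=nL^d$. For $x\sim y$, put
\begin{equation}\label{Lambda}
\Lambda_\Psi=(\E|\Psi_{xy}|^2)^{1/2}=\begin{cases}W^{(d-1)/2}&\text{in (i)},\\ W^{d/2}&\text{in (ii), (iii)},\end{cases}\qquad g=\lambda^2\Lambda_\Psi^2\le\lambda^2n .
\end{equation}
One should think of $g$ as the conductance between two adjacent blocks.

\subsection{Overview of the main results}
When $g$ is smaller than a constant, the fractional moments of the Green's function decay exponentially; see \cite{PSSS}, and \cite{YY} for model (i). We prove two results on the other side of the transition, for all three models, all $d\ge3$, and $\lambda$ below a small constant.
\begin{itemize}
\item \textbf{Absolutely continuous spectrum} (Theorem \ref{thm:ac}). If $W$ is fixed and $g\ge(\log W)^{1000}$, then the bulk spectrum on $\Z^d$ is purely absolutely continuous.
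\item \textbf{Complete delocalization} (Theorem \ref{thm:sup}). If $g\ge(\log N)^{1000}$, then all bulk eigenvectors on the torus are flat up to a power of $\log N$.
\end{itemize}
We have not optimized the exponents. We do not remove the logarithm of $W$, and we do not prove quantum unique ergodicity or quantum diffusion at fixed $W$.

Constants $c,C$, and those in $\lesssim$, $\asymp$, $O(\cdot)$, depend only on $d$ and on the bulk parameter $\kappa$. A function of the site acts as a block scalar matrix. For operators, $\re Y=(Y+Y^*)/2$ and $\im Y=(Y-Y^*)/2\ii$. Distances are $\ell^\infty$ distances.

\subsection{Ideas of the proof}
We replace the potential by a damping term, and then trade damping for randomness along the characteristic flow \cite{vSW,YauYin}. By Ward's identity, the squared resolvent entries form an electrical network. The flow leaves the resistances of this network essentially unchanged, up to a noise which is small when the conductance at the current scale is large. For $d\ge3$ this conductance grows, so the errors are summable. At fixed $W$ the estimates fail in a positive density of regions. There we continue with auxiliary randomness, and restore the true potential later, when doing so is a perturbation of negligible rank.

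The design of the proof is that of \cite{OAI}. From there we take the damping on a random active set, the three quantities carried between scales, the local tests with pending sites, their later clearing by regularized weights, the counting of witnesses, and the rank comparison in Section \ref{sec:ac}. Fourth moments of rows appeared earlier in \cite{BDH}, and the final purity argument follows \cite{JL}. No result of \cite{OAI} is used. Four points need separate treatment here.
\begin{itemize}
\item The disorder is strong. All errors must be powers of the conductance, with no loss of a power of $n$ at the early scales.
\item The blocks are complex Hermitian, so the network is not reversible.
\item The conductance changes little in one step. We use short steps of a continuous flow, on which the first-order dynamics suffices.
\item A block can have internal directions that barely couple to the outside. We control the clearing by a determinant supermartingale, and charge resonances to a Wegner estimate for the true operator.
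\end{itemize}

\medskip\noindent\textbf{Organization of the remaining text.} Section \ref{sec:main} states the results. Sections \ref{sec:pre} and \ref{sec:good} set up the network and the induction hypothesis. Section \ref{sec:flow} treats one step of the flow and proves Theorem \ref{thm:sup}. Section \ref{sec:clear} treats the clearing, Section \ref{sec:msa} assembles the scales, and Section \ref{sec:ac} proves Theorem \ref{thm:ac}.

\section{Main results}\label{sec:main}

Fix $d\ge3$ and $\kappa\in(0,1)$, and let $I_\kappa=[-2+\kappa,2-\kappa]$. Throughout, $H$ is any of the models in Definition \ref{def:model}.

\begin{theorem}[Absolutely continuous spectrum]\label{thm:ac}
There are $\lambda_0>0$ and $W_0$, depending only on $d$ and $\kappa$, with the following property. Suppose that
\begin{equation}\label{hyp}
W\ge W_0,\qquad (\log W)^{500}/\Lambda_\Psi\le\lambda\le\lambda_0 .
\end{equation}
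Then almost surely the spectrum of $H$ on $\Z^d$ contains $I_\kappa$ and is purely absolutely continuous there. Moreover, the spectral measure of every standard basis vector has positive density at almost every point of $I_\kappa$.
\end{theorem}

\begin{theorem}[Complete delocalization]\label{thm:sup}
Consider $H$ on $\T$, and suppose that $(\log N)^{500}/\Lambda_\Psi\le\lambda\le\lambda_0$. For every $D>0$ and all large $N$, with probability at least $1-N^{-D}$, every normalized eigenvector $\mathbf u$ with eigenvalue in $I_\kappa$ satisfies
\[\|\mathbf u\|_\infty^2\le C(\log N)^{1000}/N .\]
\end{theorem}

Most of the work for Theorem \ref{thm:ac} goes into the following statement.

\begin{proposition}\label{prop:cert}
Assume \eqref{hyp}, and fix $W$, $\lambda$ and $E\in I_\kappa$. For $\tau_*>0$, consider $H$ on the torus with $L=\lceil(n/\tau_*)^5\rceil$. With probability tending to $1$ as $\tau_*\to0$, there are a set $A\subset\T$ with $|A|\ge L^d/2$ and a function $Z$ supported on $A$ such that $\widehat G=(H-E-Z)^{-1}$ exists and
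\[|Z_x|\lesssim\tau_*,\qquad \im Z_x\gtrsim\tau_*,\qquad \im\tr\widehat G_{xx}\gtrsim n\qquad(x\in A).\]
\end{proposition}

\section{Preliminaries}\label{sec:pre}

We work in the setting of Proposition \ref{prop:cert}. To a scale $\tau\in[\tau_*,2]$ we attach the parameters
\begin{equation}\label{param}
\sigma=n\tau,\quad M=n/\tau,\quad \rho=M^4,\quad \fg=g(1+g/\sigma)^{1/2},\quad \delta=\fg^{-1/5},\quad Q_*=\sigma\fg^{-1/2}.
\end{equation}
We have $\fg\lesssim M\le n^2\fg^2$. Hence \eqref{hyp} gives $\log M\lesssim\fg^{1/1000}$, and both $\fg$ and $M$ are as large as we wish.

\subsection{States and the Ward Laplacian}
A \emph{state} at scale $\tau$ consists of a Hermitian nearest-neighbor block matrix, again denoted by $H$, a set $A\subset\T$ of \emph{active} sites, and a function $Z$ vanishing off $A$. We require that $|Z|\lesssim\tau$ and $\eta:=\im Z\asymp\tau$ on $A$, that $G=(H-E-Z)^{-1}$ exists, and that:
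\begin{itemize}
\item[(a)] $\|H_{xy}\|\le1$ whenever $x\sim y$ and one of $x,y$ is active;
\item[(b)] every self-avoiding path with $r$ edges contains at most $r/10+3M^2$ inactive sites.
\end{itemize}
A box has a Hamiltonian path, so by (b) at least half of the sites of any cube of side at least $\rho$ are active.

Ward's identity reads $\im G=G\eta G^*=G^*\eta G$. Let $R=\eta^{1/2}G\eta^{1/2}$, acting on the active sites. Then $\im R=RR^*=R^*R$ and $\|R\|\le1$. The matrix $S=1+2\ii R$ is unitary, and $R=SR^*=R^*S$. For $x,y\in A$ define
\[m_x=\frac1n\tr G_{xx},\qquad p_{xy}=\frac\tau n|G_{xy}|^2,\qquad K_{xy}=\frac\tau n\tr G_{xy}G_{yx},\qquad \sfc_{xy}=|R_{xy}|^2\asymp\sigma p_{xy},\]
and let $Q$ be the largest of the sums $\sum_yp_{xy}^2$ and $\sum_yp_{yx}^2$ over $x\in A$. All our states will have $\im m\asymp1$. Thus the row and column sums of $p$ and of $(|K_{xy}|)$ are $O(1)$, and
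\[\sfd_x:=\sum_y\sfc_{xy}=\sum_y\sfc_{yx}=n\eta_x\im m_x\asymp\sigma .\]
The \emph{Ward Laplacian} $\Delta=\sfd-\sfc$ has zero row and column sums, but is not symmetric. For real functions $f,h$ on $A$, put $F_f=S^*fS-f$. Then
\begin{equation}\label{form}
\Delta(f,h):=\langle f,\Delta h\rangle=\tfrac14(\tr fh-\tr fShS^*),\qquad 8\Delta(f,f)=|F_f|^2=|[S,f]|^2 .
\end{equation}
Since $f$ and $h$ commute, a variation $\dot S=\ii S\Theta$ with $\Theta$ Hermitian gives
\begin{equation}\label{var}
\dot\Delta(f,h)=-\tfrac\ii4\tr F_f[\Theta,h]=-\tfrac\ii4\tr\Theta[h,F_f].
\end{equation}
For any function $z\ge0$ on $A$,
\begin{equation}\label{RzR}
\|R^*zR\|=\|RzR^*\|\le|z^{1/2}(\im R)z^{1/2}|\le\langle z,\sfc z\rangle^{1/2}\lesssim\sigma^{1/2}\|z\|_2 .
\end{equation}
Taking $z=\sfc_{\cdot y}$ and summing over $y$, we obtain for any operator $Y$
\begin{equation}\label{gain}
\sum_{u,y}\sfc_{uy}\big(|(YR)_{yu}|^2+|(YR^*)_{yu}|^2\big)\lesssim(\sigma^3Q)^{1/2}|Y|^2 .
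\end{equation}
The same holds with $\sfc_{yu}$ in place of $\sfc_{uy}$.

\subsection{Energy norms}
A \emph{charge} is a real function $\xi$ on $A$ with zero sum, extended by zero to $\T$. Let $\|\xi\|_{-1}=\sup\{\langle\xi,v\rangle:\|\nabla v\|_2\le1\}$, where $v$ ranges over functions on $\T$. The norms
\[\|\xi\|_*^2=\frac{\|\xi\|_2^2}{\sigma}+\frac{\|\xi\|_{-1}^2}{g},\qquad \|f\|_\circ^2=\inf_v\big\{\sigma\|f-v\|_{\ell^2(A)}^2+g\|\nabla v\|_2^2\big\}\]
on charges and on functions modulo constants are dual to each other. We use the same symbols for the induced norms of bilinear forms. The next lemma is the only place where $d\ge3$ enters.

\begin{lemma}\label{lem:norm}
For $0<\varepsilon\le1$ we have $\|\xi\|_{-1}^2/g\lesssim\varepsilon^2\|\xi\|_2^2/\sigma+\|\xi\|_1^2/(\varepsilon\fg)$. Every $f$ can be written as $\alpha+v$ plus a constant, with $\sigma\|\alpha\|_2^2+\fg\|v\|_\infty^2\lesssim\|f\|_\circ^2$.
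\end{lemma}
\begin{proof}
Let $r=\varepsilon(g/\sigma)^{1/2}$. If $r\ge1$, the Fourier modes $|k|\ge1/r$ contribute $O(r^2\|\xi\|_2^2)$ to $\|\xi\|_{-1}^2$. The others contribute at most $C\|\xi\|_1^2L^{-d}\sum_{0<|k|<1/r}|k|^{-2}\lesssim\|\xi\|_1^2/r$, and $gr\asymp\varepsilon\fg$. If $r<1$, then $\varepsilon\fg\lesssim g$, and we treat all modes in the second way. For the last claim, split the minimizing $v$ at the same frequency, with $\varepsilon=1$.
\end{proof}

\subsection{Locality}
A matrix indexed by sites is \emph{localized near} $B\subset\T$ if its $(x,y)$ entry has size at most $e^{-\sqrt r}$ whenever $r:=\max\{\dist(x,B),\dist(y,B)\}\ge\rho$.

\begin{lemma}\label{lem:loc}
Suppose that $(H-E-Z)v=0$ outside $B$. Then, for $r\ge\rho$,
\[\sum_{\dist(x,B)\ge r}\eta_x|v_x|^2\le e^{-r^{2/3}}\sum_{x\notin B}\eta_x|v_x|^2 .\]
Consequently, $p_{xy},|K_{xy}|,\sfc_{xy}\le e^{-\sqrt r}$ if $\dist(x,y)=r\ge\rho$. If two states differ only inside $B$, then the differences of $G|_A$, $m$, $p$, $K$ and $\Delta$ are localized near $B$.
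\end{lemma}
\begin{proof}
Give cost $0$ to the edges that touch $B$ or an inactive site, and cost $1$ to the others. Let $D(x)$ be the least cost of a path from $B$ to $x$. By (b), $D(x)\ge\dist(x,B)/2-CM^2$. The weight $\omega=e^{c\tau D}-1$ vanishes on $B$, and only edges of cost $1$ contribute to $[\omega,H]$. By (a), for small $c$,
\[\sum_x\omega_x\eta_x|v_x|^2=\im\langle\omega v,Hv\rangle\le\tfrac12\sum_{x\notin B}e^{c\tau D(x)}\eta_x|v_x|^2 .\]
Hence $\sum_{x\notin B}e^{c\tau D}\eta|v|^2\le2\sum_{x\notin B}\eta|v|^2$. Since $\tau\ge r^{-1/4}$, this gives the first claim. Apply it to the columns of $G$ and of the difference of two resolvents, and to their adjoints. The right side is bounded by Ward's identity.
\end{proof}

The proof uses nothing about $\eta$ inside $B$, so we may also apply the lemma while the damping in $B$ decreases to zero. For a box $B$, let $B^+$ be its $2\rho$-neighborhood.

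\begin{lemma}\label{lem:sum}
Let $B_j$ be boxes with sides between $\rho$ and $C\rho$, such that every cube of side $\rho$ meets $O(1)$ of them. Let $\cL_j$ be localized near $B_j$, with zero row and column sums. If $|\cL_j(f,h)|\le\varepsilon\|f\|_\circ\|h\|_\circ$ for all $f,h$ supported in $B_j^+$, then $\|\sum_j\cL_j\|_\circ\lesssim\varepsilon+M^{-1}$. The analogous statement holds for the $\ell^2$ operator norm, without the condition on sums.
\end{lemma}
\begin{proof}
Write $f=\alpha+v$, with $v$ the minimizer in $\|f\|_\circ$. Let $v_j$ be the average of $v$ over $B_j^+$. Let $\chi_j$ be supported in $B_j^+$ and equal to $1$ within distance $\rho$ of $B_j$, with $|\nabla\chi_j|\lesssim1/\rho$. By Poincar\'e's inequality, $f_j=\chi_j(f-v_j)$ satisfies $\sum_j\|f_j\|_\circ^2\lesssim\|f\|_\circ^2$. Define $h_j$ likewise. Then $\sum_j|\cL_j(f_j,h_j)|\lesssim\varepsilon\|f\|_\circ\|h\|_\circ$.

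Since $\cL_j$ annihilates constants, $\cL_j(f,h)-\cL_j(f_j,h_j)$ involves only entries with $r\ge\rho$. On the $r$-neighborhood of $B_j$, the $\ell^2$ norm of $f-v_j$ is at most $r^C$ times that of $(\alpha,\nabla v)$. Each site lies in $O(r^d)$ such neighborhoods, and $\sigma,g\ge1/M$. So these terms total at most $M\sum_{r\ge\rho}r^Ce^{-\sqrt r}\|f\|_\circ\|h\|_\circ$. For the operator norm, use $f_j=\chi_jf$.
\end{proof}

\subsection{A martingale inequality}
The following is a continuous version of the matrix Freedman inequality \cite{Tr}.

\begin{lemma}\label{lem:mart}
Let $Y_t=\int_0^t\sum_iA_i\,\dd\beta_i$ be a $k\times k'$ matrix martingale, where the $\beta_i$ are independent real Brownian motions. If $\|\sum A_iA_i^*\|$ and $\|\sum A_i^*A_i\|$ are always at most $s^2$, then $\P(\sup_{t\le1}\|Y_t\|\ge r)\le(k+k')e^{-r^2/2s^2}$.
\end{lemma}
\begin{proof}
Let $\widehat Y$ be the Hermitian dilation of $Y$. For Hermitian $U$ and $A$, the second derivative of $\tr e^U$ in the direction $A$ is at most $\tr e^UA^2$. By It\^o's formula, $e^{-a^2s^2t/2}\tr e^{a\widehat Y_t}$ is a supermartingale. Take $a=r/s^2$.
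\end{proof}

We call $s^2$ the \emph{variance rate}. It is at most $\sum_i|A_i|^2$.

\section{Good states}\label{sec:good}

\subsection{The initial state}
Put $\tau_0=1+\tau_*$. Call a hopping block \emph{regular} if $\|\Psi_{xy}\|\le2d$ and $\Lambda_\Psi^2/2\le|\Psi_{xy}|^2\le2\Lambda_\Psi^2$. In models (i) and (ii) all hopping blocks are regular, and $\|\Psi_{xx}\|\le2d$. In model (iii) each one is regular with probability at least $1-e^{-cn}$. When $\Delta$ is a bijection from functions modulo constants to charges, we denote its inverse by $X$ and regard it as a bilinear form on charges.

\begin{lemma}\label{lem:init}
Let $H=\lambda\Psi$ with all hopping blocks regular, $A=\T$ and $\tau=\tau_0$. If $\lambda_0$ is small, there is a function $b^0$ with $|b^0|\lesssim1$ and $\im b^0\gtrsim1$ such that, for $Z=\tau b^0$, we have $m=b^0$, $Q\le Q_*$ and $\re(1-K)\ge c_0$ for a constant $c_0\in(0,1/2)$. Moreover, the form $\Xi:=X-\sfd^{-1}$ satisfies
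\begin{equation}\label{Xi}
\Xi(\xi,\xi)\gtrsim\|\xi\|_{-1}^2/g,\qquad|\Xi(\xi,\xi')|\lesssim\|\xi\|_{-1}\|\xi'\|_{-1}/g .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mu\in\C_+$ solve $\mu(E+\tau\mu)=-1$. Then $\im\mu\gtrsim1$ and $\re(1-\tau\mu^2)=2\tau(\im\mu)^2$. For $Z=\tau b$ with $\|b-\mu\|_\infty\lesssim\lambda$, we have $G=-(E+\tau b)^{-1}+O(\lambda)=\mu+O(\lambda)$ in operator norm. So $b\mapsto b+(m-b)/(1-\tau\mu^2)$ is a contraction of a ball of radius $C\lambda$ about $\mu$ in $\ell^\infty$. Let $b^0$ be its fixed point. Then $K=\tau\mu^2+O(\lambda)$ in operator norm, and $Q\lesssim1$, while $Q_*\gtrsim\sqrt n$.

Both $R$ and $R^{-1}$ are bounded, and $[R,f]=-R[R^{-1},f]R$. Thus $\Delta(f,f)\asymp|[\lambda\Psi,f]|^2\asymp g\|\nabla f\|_2^2$. Next, multiply the off-diagonal part $\Psi'$ of $\Psi$ by $s\in[0,1]$, keeping $Z$ fixed. At $s=0$ we have $\Delta=0$. Formula \eqref{var} applies with $\Theta=-2\lambda R^*\eta^{-1/2}\Psi'\eta^{-1/2}R$. For all $s$ we have $|F_f|\lesssim g^{1/2}\|\nabla f\|_2$ and $|[\Theta,h]|\lesssim g^{1/2}\|\nabla h\|_2$. Hence $|\Delta(f,h)|\lesssim g\|\nabla f\|_2\|\nabla h\|_2$, and $X$ satisfies \eqref{Xi}. So does $\Xi$, because $\langle\xi,\sfd^{-1}\xi\rangle\lesssim\|\xi\|_2^2/n\lesssim\lambda^2\|\xi\|_{-1}^2/g$.
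\end{proof}

\subsection{The induction hypothesis}
From now on $b^0$ and $\Xi$ are fixed, and $\fe_0$ is a sufficiently small constant.

\begin{definition}\label{def:good}
Let $\fe\le\fe_0$. A state with $Z=\tau b$ on $A$ is \emph{$(\fe,s)$-good} if
\begin{itemize}
\item[(G1)] $m=b$ and $|b-b^0|\le\fe$ on $A$;
\item[(G2)] $Q\le(1+s)Q_*$;
\item[(G3)] $\re(1-K)\ge(1-s)c_0$;
\item[(G4)] $X$ exists and $\|X-\sfd^{-1}-\Xi\|_*\le\fe$.
\end{itemize}
\end{definition}

We always take $s\le\fg^{-1/100}$. The initial state is $(0,0)$-good. By \eqref{Xi} and (G4), $X$ is bounded and coercive for $\|\cdot\|_*$. Therefore $\|X\|_*+\|\Delta\|_\circ\lesssim1$ in a good state.

\begin{lemma}[Smoothing]\label{lem:smooth}
In a good state, if $\|z\|_1\lesssim1$ and $\|z\|_2^2\lesssim Q_*$, then $\|\sfc z\|_2\lesssim(\fe_0+\fg^{-1/6})\sigma Q_*^{1/2}$.
\end{lemma}
\begin{proof}
Choose a constant $\bar z=O(1/|A|)$ so that $\xi=\sfd(z-\bar z)$ is a charge. Since $|A|\gtrsim\fg/\sigma$, we have $\|\bar z\|_{\ell^2(A)}\lesssim\fg^{-1/4}Q_*^{1/2}$. By (G4), \eqref{Xi} and Lemma \ref{lem:norm} with $\varepsilon=\fg^{-1/6}$,
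\[\|X\xi-\sfd^{-1}\xi\|_\circ\lesssim\fe_0\|\xi\|_*+g^{-1/2}\|\xi\|_{-1}\lesssim(\fe_0+\fg^{-1/6})(\sigma Q_*)^{1/2}.\]
Now apply $\Delta$. We have $\Delta(X\xi-\sfd^{-1}\xi)=\sfc(z-\bar z)$, and $\|\cdot\|_2\le\sigma^{1/2}\|\cdot\|_*$.
\end{proof}

\begin{lemma}[Reset]\label{lem:reset}
Suppose that $Z=\tau b$, $\|m-b\|_\infty\lesssim\delta$, $\re(1-K)\ge c_0/2$, $\|\Delta\|_\circ\lesssim1$ and $Q\lesssim Q_*$. Then $b$ can be changed so that $m=b$. In doing so, $b$, $\sfd/\sigma$, $K$, $\Delta$ and $Q/Q_*$ change by $O(\fg^{-1/20})$, measured in $\ell^\infty$ for $b$ and $\sfd/\sigma$, in operator norm for $K$, and in $\|\cdot\|_\circ$ for $\Delta$.
\end{lemma}
\begin{proof}
Consider first any variation with $|\dot Z|\le\varepsilon\tau$. By Ward's identity and $\|R\|\le1$, the blocks of $\dot G=G\dot ZG$ satisfy
\[|\dot G_{xy}|\lesssim\varepsilon n,\qquad \sum_{y\in A}(|\dot G_{xy}|^2+|\dot G_{yx}|^2)\lesssim\varepsilon^2n/\tau .\]
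Thus $\|\dot K\|\lesssim\varepsilon$ by Schur's test, and $Q^{1/4}$ varies at rate $O(\varepsilon\sigma^{1/4})$. A direct computation gives $\dot S=\ii S\Theta$ with
\[\Theta=2R^*(\re\dot Z/\eta)R+\im\big((\dot\eta/\eta)S\big).\]
So $|[\Theta,h]|\lesssim\varepsilon|[S,h]|$, and \eqref{form} and \eqref{var} give $\|\dot\Delta\|_\circ\lesssim\varepsilon\|\Delta\|_\circ$.

Now solve $\dot b=\psi$ with $\psi=m-b$. Then $\dot\psi=(K-1)\psi$. We argue as long as $\int\|\psi\|_\infty\le\delta(\log M)^2$, so that $\re(1-K)\ge c_0/4$. Ward's identity gives $\sum_y|K_{xy}|\im b_y\le\im b_x+\im\psi_x$. Hence $u=\max_x|\psi_x|/\im b_x$ satisfies $\dot u\lesssim u^2$, and $\|\psi\|_\infty\lesssim\delta$ up to time $c/\delta$.

For later times, let $\omega(x)=(1+\dist(x,x_0)/\rho^2)^{-d}$. By Lemma \ref{lem:loc}, $\|\omega K\omega^{-1}-K\|\lesssim1/\rho$. So $|\psi_{x_0}(t)|\le\|\omega\psi(t)\|_2\lesssim e^{-ct}\rho^d\delta$. Together, the two bounds give $\int_0^\infty\|\psi\|_\infty\lesssim\delta\log M$. This closes the continuity argument, and $b$ converges to a solution of $m=b$. The largest of the resulting changes is that of $Q/Q_*$, which is $O(\fg^{1/8}\delta\log M)$.
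\end{proof}

\section{One step of the flow}\label{sec:flow}

Let $B_u(t)$ be independent Hermitian Brownian motions in the blocks $u$, with $B_u(1)$ distributed as $V_{uu}$. Given speeds $a_u\ge0$, let $\dd H=\sum_u\sqrt{a_u}\,\dd B_u$, and let $Z$ have finite variation. It\^o's formula gives
\begin{equation}\label{ito}
\dd G=-G\,\dd H\,G+G(am\,\dd t+\dd Z)G .
\end{equation}
The martingale $\int\tr Y\dd H$ has variance rate $n^{-1}\sum_ua_u|Y_{uu}|^2$.

Let $\fg^{-1/200}\le\theta\le2\fg^{-1/200}$. Partition $\T$ into boxes, called \emph{tiles}, with sides between $\rho$ and $2\rho$. In a \emph{sweep} we visit the tiles one at a time. In the tile $B$ we run the flow for unit time, with
\[a=\theta\tau\mathbf 1_{A\cap B},\qquad\dd Z=-am\,\dd t .\]
The drift in \eqref{ito} then vanishes.

\begin{proposition}\label{prop:sweep}
Start from an $(\fe,\fg^{-1/100})$-good state with $\fe\le\fe_0/2$. For each tile there is a notion of success, determined by the current state and the noise in that tile, with the following properties. If all earlier tiles succeeded, the conditional probability of failure is at most $\exp(-\fg^{1/50})$. If all tiles succeed, then after a reset the state is $(\fe+C\theta^{3/2},0)$-good at scale $(1-\theta)\tau$, and each $H_{xx}$ has changed by at most $1$ in norm.
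\end{proposition}

\begin{proof}
The subscript $0$ refers to the beginning of the sweep, and $b=Z_0/\tau$. Until Step 4, all norms and normalizations use the initial $\tau$. Call a state \emph{controlled} if
\[\|m-b\|_\infty\le\delta,\qquad Q\le2Q_*,\qquad\|\Delta-\Delta_0\|_\circ\le\theta^{3/4},\qquad\|K-K_0\|\le\theta^{3/4}.\]

\emph{Step 1: Definition of success.} The tile $B$ succeeds if the following hold for all $t\le1$ and $x\in A\cap B^+$.
\begin{itemize}
\item[(S1)] $|m_x(t)-m_x(0)|\le\fg^{-0.22}$.
\item[(S2)] $\sum_yp_{xy}^2$ and $\sum_yp_{yx}^2$ exceed their values at $t=0$ by at most $C(\fe_0+\theta^{3/4})\theta Q_*$.
\item[(S3)] On functions supported in $B^+$, the forms
\[\Delta(t)-\Delta(0)+t\theta\Delta_0\mathbf 1_B\sfd_0^{-1}\Delta_0\quad\text{and}\quad K(t)-K(0)-t\theta K_0\mathbf 1_BK_0\]
have $\circ$-norm and operator norm, respectively, at most $\theta^{3/2}$.
\item[(S4)] $\|H_{xx}(t)-H_{xx}(0)\|\le1$.
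\end{itemize}
Suppose that the earlier tiles succeeded and that (S1)--(S3) hold up to time $t$. Then Lemmas \ref{lem:loc} and \ref{lem:sum} give $\|m-b\|_\infty\lesssim\fg^{-0.22}$, $Q\le(1+O(\theta))Q_*$ and $\|\Delta-\Delta_0\|_\circ+\|K-K_0\|\lesssim\theta$. So it suffices to verify (S1)--(S3) up to the first time at which the state ceases to be controlled. Condition (S4) fails with probability at most $e^{-cM}$.

\emph{Step 2: The drifts.} The function $m$ is a martingale. By \eqref{ito}, the drifts of $p$ and $K$ are $\theta p\mathbf 1_Bp$ and $\theta K\mathbf 1_BK$. Put $k_u=a_u/(n\eta_u^2)$, so that $\dot\eta_u=-k_u\sfd_u\eta_u$. The drift of $\sfc$ is then $\sfc k\sfc-\sfd k\sfc-\sfc k\sfd$, and that of $\sfd$ is $-k\sfd^2$. Hence the drift of $\Delta$ is
\[-\Delta k\Delta,\qquad\text{where}\quad k=(1+O(\theta))\,\theta\mathbf 1_B\sfd_0^{-1}.\]
In a controlled state, the drifts of $\Delta$ and $K$ differ from the terms in (S3) by $O(\theta^{7/4})$.

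The variance rate of $p_{xy}$ is $O(\theta p_{xy}(p^2)_{xy})$. So, with $z=p_{x\cdot}$, the drift of $\|z\|_2^2$ is
\[O(\theta\langle z,pz\rangle)=O(\theta\sigma^{-1}\langle z,\sfc z\rangle).\]
Since $\|\sfc-\sfc_0\|\lesssim\theta^{3/4}\sigma$, Lemma \ref{lem:smooth} bounds this by $C(\fe_0+\theta^{3/4})\theta Q_*$. Columns are treated in the same way.

\emph{Step 3: The martingales.} The variance rate of $m_x$ is at most
\[n^{-3}\sum_ua_u|G_{xu}|^2|G_{ux}|^2\le\theta Q/\sigma\lesssim\fg^{-1/2}.\]

Next consider $\|z\|_2^2$, with $z=p_{x\cdot}$. Its martingale differential is $-4(\tau/n)\re\tr(GzG^*P_xG\,\dd H)$. With $\tilde z=\tau z/\eta\asymp z$, its variance rate is therefore at most $C\sigma^{-2}|z^{1/2}R\tilde zR^*P_x|^2$. Split $\tilde z$ according to whether $z_y\le q$, where $q=Q_*^{3/4}\sigma^{1/4}$. By \eqref{RzR}, the part $z_y\le q$ contributes at most
\[C\sigma^{-2}(\sigma Q_*)^{1/2}\sigma\sum_{z_y\le q}z_y^3\lesssim\sigma^{-1/2}Q_*^{3/2}q .\]
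By the triangle inequality in $y$, the other part contributes at most
\[C\sigma^{-2}\Big(\sum_{z_y>q}z_y\sfc_{xy}^{1/2}\Big)^2\max_y\sum_uz_u\sfc_{uy}\lesssim Q_*\Big(\sum_{z_y>q}z_y^{3/2}\Big)^2\lesssim Q_*^3/q .\]
Both bounds equal $Q_*^2\fg^{-1/8}$.

For $\Delta$, the martingale part of $\dd S$ is $\ii S\Theta$ with $\Theta=-2R^*\eta^{-1/2}\dd H\,\eta^{-1/2}R$. Fix $f$ with $\|f\|_\circ\le1$, so that $|F_f|\lesssim1$. By \eqref{var}, the noise at site $u$ acts on $h$ through the matrix-valued charge
\[\xi^u_y=(R[P_y,F_f]R^*)_{uu},\qquad|\xi^u_y|\le2\sfc_{uy}^{1/2}|(F_fR^*)_{yu}| .\]
Sum the variance rates of $\Delta(f,h)$ over an orthonormal basis of functions $h$ for $\|\cdot\|_\circ$. By Lemma \ref{lem:norm}, Minkowski's inequality and \eqref{gain}, the result is at most a constant times
\[\frac1{\sigma^2}\sum_{u,y}|\xi_y^u|^2+\frac1{\sigma\fg}\sum_u\Big(\sum_y|\xi^u_y|\Big)^2\lesssim\Big(\frac Q\sigma\Big)^{1/2}|F_f|^2+\frac1\fg|F_fR^*|^2\lesssim\fg^{-1/4}.\]
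Interchanging $S$ and $S^*$ gives the same bound with the roles of $f$ and $h$ reversed. So the matrix martingale in $\Delta$ has variance rate $O(\fg^{-1/4})$.

Finally, the martingale differential of $(\tau/n)\tr fGhG$ is $-(\tau/n)\tr(GhGfG+GfGhG)\dd H$. Put $\tilde f=\tau f/\eta$ and sum the variance rates over $h=P_y$. By \eqref{gain}, the first term gives at most
\[C\sigma^{-3}\sum_{u,y}\sfc_{uy}|(R\tilde fR)_{yu}|^2\lesssim\sigma^{-3}(\sigma^3Q)^{1/2}|R\tilde f|^2\lesssim\fg^{-1/4}\|f\|_2^2 .\]
The second term is handled by taking adjoints, and the form is symmetric in $f$ and $h$.

Apply Lemma \ref{lem:mart} with the threshold $\fg^{-0.22}$ for $m_x$, $\fg^{-1/20}Q_*$ for $\|z\|_2^2$, and $\fg^{-1/20}$ for $\Delta$ and $K$ restricted to $B^+$. The number of martingales and their dimensions are at most $M^C$. The failure probability is thus at most $M^C\exp(-c\fg^{1/40})\le\exp(-\fg^{1/50})$.

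\emph{Step 4: The new state.} After a successful sweep, $Z=(1-\theta)\tau b'$ with $b'=b+O(\theta\delta)$. We now normalize $p$ and $K$ with the new scale, and apply Lemma \ref{lem:reset}. Using Lemma \ref{lem:sum}, the resulting quantities satisfy
\[\Delta'=\Delta_0-\theta\Delta_0\sfd_0^{-1}\Delta_0+O(\theta^{3/2}),\qquad K'=K_0-\theta K_0(1-K_0)+O(\theta^{3/2}),\]
as well as $\sfd'=(1-\theta+O(\theta^2))\sfd_0$ and $Q'\le(1-\theta)^2(1+C\fe_0\theta+C\theta^{7/4})Q_*$.

Condition (G1) is clear. The new value of $Q_*$ is at least $(1-\theta)^{5/4}Q_*$, so (G2) holds with $s=0$ if $\fe_0$ is small. Inverting the first formula gives $X'=X_0+\theta\sfd_0^{-1}+O(\theta^{3/2})$. Hence $X-\sfd^{-1}$ has changed by $O(\theta^{3/2})$. Since the norm $\|\xi\|_*$ of a charge increases as $\tau$ decreases, (G4) follows.

For (G3), let $Y=(1-K)^{-1}$ and $j=1/(2c_0)>1$. The inequality $\re(1-K)\ge c_0$ is equivalent to $\|Y-j\|\le j$. We have $\|Y_0-j\|\le j+O(\theta^2)$ and $Y'=(1-\theta)Y_0+\theta+O(\theta^{3/2})$. Therefore $\|Y'-j\|\le j-\theta+O(\theta^{3/2})<j$.
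\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:sup}]
Repeat Sections \ref{sec:good} and \ref{sec:flow} with the constant value $\fg=(\log N)^{1000}\le g$, with $A=\T$, with the single tile $B=\T$, and with $\tau_*=\fg/N$. Lemma \ref{lem:norm} remains true because we have only decreased $\fg$. The condition $|A|\ge\fg/\sigma$ in Lemma \ref{lem:smooth} holds for $\tau\ge\tau_*$. Lemmas \ref{lem:loc} and \ref{lem:sum} and condition (S4) are not needed. In Lemma \ref{lem:reset} we take $\omega=1$, and $\log N$ replaces $\log M$ everywhere. There are $O(\theta^{-1}\log N)$ steps from $\tau_0$ to $\tau_*$, so $\fe\lesssim\theta^{1/2}\log N=o(1)$.

For each standard basis vector $e$, include in $Q$ the row $z_y=\tau|e^*GP_y|^2$ and the corresponding column. As long as $|G_{ee}|\lesssim1$, their sums are $O(1)$. The estimates for rows in Steps 2 and 3 and in Lemma \ref{lem:reset} then apply with $P_x$ replaced by $\sqrt n\,ee^*$. The variance rate of $G_{ee}$ is at most $\theta Q/\sigma$, and a reset changes $G_{ee}$ by $O(\delta\log N)$. So its total change is $o(1)$.

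At the end, the total variance added is $\tau_0-\tau_*=1$. Thus $H$ has the true law, and $\widehat G=(H-E-Z)^{-1}$ satisfies $|Z|\asymp\im Z\asymp\tau_*$ and $|\widehat G_{ee}|\lesssim1$. The failure probability is at most $N^C\exp(-(\log N)^{20})$, so we may take a union bound over a $\tau_*$-net of energies $E$. If $H\mathbf u=E'\mathbf u$ with $|E'-E|\le\tau_*$, then $\mathbf u=\widehat G(E'-E-Z)\mathbf u$. Therefore
\[|\langle e,\mathbf u\rangle|^2\lesssim\tau_*^2\|\widehat G^*e\|^2\lesssim\tau_*\im\widehat G_{ee}\lesssim\tau_* .\qedhere\]
\end{proof}

\section{Clearing}\label{sec:clear}

We return to the parameters \eqref{param}. Fix a small absolute constant $\nu>0$, and put $\fa=\lceil10d/\nu\rceil$ and $J=4\fa$. In this section we assume that $n\le M^\nu$ and $\tau_*\le\tau^2$. We write $a\pl a'$ if $a\le M^{C\nu}a'$ with an absolute constant $C$, and we choose $\nu$ so that all such factors are below $\fg^{1/1000}$. In this notation, $\tau^{-1}\pl\fg^2\pl\tau^{-1}$.

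To \emph{close} a set $U\subset A$ means to run the flow for unit time with $a=(\tau-\tau_*)\mathbf 1_U$ and $\dd Z=-\tau b\mathbf 1_U\dd t$, and then to remove $U$ from $A$. Afterwards $Z=0$ on $U$.

A \emph{core} is a set $\cC\subset A$ with at most $M^\nu$ sites and diameter at most $100J\rho$. We wish to add to $H$ a Hermitian matrix $\cW$ supported on $\cC\times\cC$. This changes $G$ by $-G_{\cdot\cC}\cT G_{\cC\cdot}$, where $\cT=(1+\cW G_{\cC\cC})^{-1}\cW$. Let $\zeta=\exp(-M^\nu)$. We call the replacement \emph{resonant} if $\cT$ does not exist or $\|\cT\|>1/\zeta$.

\begin{proposition}\label{prop:clear}
Start from an $(\fe,0)$-good state with $\fe\le\fe_0/2$, and a family of cores at mutual distances greater than $10\rho$. Assume that (b) persists if at most $M^2$ sites within distance $\rho$ of each core become inactive.

For each core in turn, there is a \emph{preparation} which closes the core, changing its blocks by at most $1$ in norm, and then closes further adaptively chosen sets within distance $\rho$ of it. At most $M^2$ sites are closed, and the preparation fails with conditional probability at most $\exp(-M^{\nu/2})$.

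After a successful preparation, make an arbitrary replacement $\cW$. If the preparation fails or the replacement is resonant, undo all changes for this core. After all cores are treated and a reset is made, the state is $(\fe+\fg^{-1/100},\fg^{-1/100})$-good.
\end{proposition}

\begin{proof}
Call a state \emph{tame} if $\|m-b\|_\infty\le\delta$ and $Q\le2Q_*$. For each core we make $\pl1$ operations, and we shall show that each of them changes $G$ on the active sites by a matrix $\Gamma'$ with
\begin{equation}\label{small}
\max_{x,y}|\Gamma'_{xy}|\pl\fg^{-1/4},\qquad\max_x\tau\sum_y(|\Gamma'_{xy}|^2+|\Gamma'_{yx}|^2)\pl\fg^{-1/8},\qquad\tau^2\sum_{x,y}|\Gamma'_{xy}|^2\pl\fg^{1/4}.
\end{equation}
Then the total change for the core also satisfies \eqref{small}. It alters $m$ by $\pl\fg^{-1/4}$, and $Q^{1/4}$ by $\pl\fg^{-1/32}Q_*^{1/4}$. The changes for different cores are localized near them, so the state stays tame throughout.

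\emph{Step 1: Closing a set.} Let $U$ lie within distance $\rho$ of $\cC$, with $\tau|U|\pl\fg^{1/4}$. We stop the flow if tameness is lost. Until then, the Cauchy--Schwarz inequality gives
\begin{equation}\label{pU}
\max_x\sum_{u\in U}(p_{xu}+p_{ux})\le2(Q|U|)^{1/2}\pl\fg^{-1/8}.
\end{equation}
With Ward's identity on $A\setminus U$, this shows that the row and column sums of $p$ stay bounded.

For fixed matrices $\Phi,\Phi'$, consider $Y=\Phi^*G\Phi'$. The total quadratic variation of its entries grows at a rate at most
\[q_t=\frac\tau n\sum_{u\in U}|\Phi^*GP_u|^2|P_uG\Phi'|^2 .\]
The coefficient $am+\dot Z$ in \eqref{ito} is $O(\tau\delta)$. So the squared norm of the drift of $Y$ is at most $C\delta^2n\tau|U|q_t\le q_t$. Apply Lemma \ref{lem:mart} after a time change, at each dyadic value of $\int q_t$. Outside an event of probability $\exp(-M^{2\nu/3})$, and as long as $\int q\le M^C$, we get
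\begin{equation}\label{self}
|Y_t-Y_0|^2\le M^\nu\Big(\int_0^tq_{t'}\,\dd t'+M^{-20d}\Big).
\end{equation}
We use this for $Y=G_{xy}$ with $x,y$ within distance $3\rho$ of $\cC$. The changes of the other entries are negligible by Lemma \ref{lem:loc}. Here $q_t=(n/\tau)\sum_{u\in U}p_{xu}p_{uy}\pl Q/\tau\pl\fg^{-1/2}$. Summing $q_t$ over one index or over both, and using \eqref{pU} and $\tau|U|\pl\fg^{1/4}$, we obtain \eqref{small}. In particular, the flow is not stopped.

We first close $U=\cC$ in this way, and also require that its blocks change by at most $1$. The latter fails with probability at most $e^{-cM^{1/2}}$.

\emph{Step 2: The rounds.} Put $r=n|\cC|\pl1$, and define
\[\Gamma=\im G_{\cC\cC}+\zeta,\qquad w_x=|G_{x\cC}\Gamma^{-1/2}|^2+|\Gamma^{-1/2}G_{\cC x}|^2\quad(x\in A).\]
By Ward's identity, $\sum_x\eta_xw_x\le2r$. By Lemma \ref{lem:loc}, $w_x$ is negligible beyond distance $\rho$ from $\cC$. Our aim is to reach $\max w\lesssim\fg^{-1/4}$.

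In each round we have a threshold $t_*\ge\fg^{-1/4}$, initially equal to $\fg^{-1/4}$. We close $U=\{x\in A:w_x>t_*\}$, and the preparation ends when this set is empty. Step 1 applies, since $\tau|U|\pl\fg^{1/4}$. Let $\Gamma_{\rm new}$ be the value of $\Gamma$ after the round. The round is \emph{regular} if $\Gamma_{\rm new}\ge\Gamma/2$. After a regular round we multiply $t_*$ by $10$. After any other round we return to $t_*=\fg^{-1/4}$.

We claim that $20$ consecutive regular rounds end the preparation. Let $\mu=\tau\sum_Uw_u\pl1$. During the round, let $\tilde w_x(t)$ be defined like $w_x$, with the current $G$ and the initial $\Gamma$. We also stop the flow if $\tau\sum_U\tilde w_u$ reaches $5\mu$. Apply \eqref{self} to $G_{x\cC}\Gamma^{-1/2}$ and $\Gamma^{-1/2}G_{\cC x}$, for $x$ within distance $\rho$ of $\cC$. This gives
\[\tilde w_x(t)\le2w_x+CM^\nu(j_x+M^{-20d}),\qquad j_x=\int\sum_{u\in U}(p_{xu}+p_{ux})\tilde w_u\,\dd t' .\]
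Summing over $x\in U$ and using \eqref{pU} shows that the new stopping rule is not triggered. Hence $\|j\|_2\lesssim Q_*^{1/2}\mu/\tau$.

In a regular round, the new weights satisfy $w_x^{\rm new}\le2\tilde w_x(1)$. If $x\notin U$ and $w^{\rm new}_x>10t_*$, it follows that $M^\nu j_x\gtrsim t_*$ and $w_x^{\rm new}\lesssim(M^\nu j_x)^2/t_*$. So the next value of $\mu$ satisfies
\[\mu_{\rm new}\pl\frac{Q_*\mu^2}{\tau t_*}\pl\fg^{-1/4}\mu .\]
After $20$ such rounds we have $\mu<\tau t_*$, which means that $U$ is empty. This proves the claim.

\emph{Step 3: The number of irregular rounds.} During a round, let $Y_t=\Gamma^{-1/2}(\im G_{\cC\cC}(t)+\zeta)\Gamma^{-1/2}$. This matrix is positive definite, and $Y_0=1$. By \eqref{ito}, the drift of $\tr Y_t$ is $O(\delta\tau\sum_U\tilde w_u)\pl\delta$. So the stopped value $Y$ satisfies $\E\tr Y\le r(1+\varepsilon)$ with $\varepsilon\pl\delta$, conditionally on the past.

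Apply the arithmetic-geometric mean inequality to the $r$ eigenvalues of $Y$ together with $r$ ones. In an irregular round, some eigenvalue $y$ is below $1/2$. In that case, first replace the pair $(y,1)$ by two copies of its mean, which multiplies the product by at least $9/8$. We obtain
\[(\det Y)^{1/2r}(9/8)^{\mathbf 1(\text{irregular})/2r}\le\tfrac12(1+r^{-1}\tr Y).\]
Let $\iota$ be the number of irregular rounds so far. Consider $(\det\Gamma)^{1/2r}(9/8)^{\iota/2r}$, set to zero once a bound \eqref{self} has failed. It starts below $Cr^{1/2}$, and its expectation grows by a factor of at most $1+\varepsilon$ per round. We declare failure if $\iota$ reaches $40rM^\nu$. Then there are $\pl1$ rounds in all, so these factors have bounded product. Since $\Gamma\ge\zeta$, Markov's inequality bounds the probability of this failure by $e^{-M^\nu}$. Altogether, the preparation fails with probability at most $\exp(-M^{\nu/2})$, and it closes $\pl\tau^{-1}\fg^{1/4}$ sites, which is fewer than $M^2$.

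\emph{Step 4: The replacement.} Put $I=\im G_{\cC\cC}$. Since $\cW$ is Hermitian, $-\im\cT=\cT^*I\cT=\cT I\cT^*$. Therefore $\|I^{1/2}\cT I^{1/2}\|\le1$, and $\|I^{1/2}\cT\|^2$ and $\|\cT I^{1/2}\|^2$ are at most $\|\cT\|$. For a nonresonant replacement it follows that $\|\Gamma^{1/2}\cT\Gamma^{1/2}\|\le4$. So $G_{xy}$ changes by at most $4(w_xw_y)^{1/2}$. As $\max w\lesssim\fg^{-1/4}$ and $\tau\sum w\pl1$, we again have \eqref{small}.

\emph{Step 5: The Laplacian.} Now let $U$ be the set of all sites closed for one core. Unprimed and primed quantities refer to the states before and after treating it, and we extend $R'$ and $\Delta'$ by zero on $U$. The bound \eqref{pU} holds for this $U$. Let $\bar f$ be the average of $f$ over the sites which remain active within distance $\rho$ of a fixed site of the core. There are at least $c\rho^d$ of them. Define
\begin{equation}\label{star}
\cL(f,h)=\Delta'(f,h)-\Delta(f,h)+\sum_{u\in U}\sfd_u(f_u-\bar f)(h_u-\bar h).
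\end{equation}
This form annihilates constants, and it is localized near a box containing the $\rho$-neighborhood of the core. We claim that $\|\cL\|_\circ\pl\fg^{-1/16}$, where the norm refers to the active set before the first core. By induction over the cores and Lemma \ref{lem:sum}, we may assume that $\Delta(f,f)\lesssim\|f\|_\circ^2$.

Take $f=\alpha+v$ and $h=\alpha'+v'$ of unit norm, decomposed as in Lemma \ref{lem:norm}. Put $h^\flat=h-\alpha'\mathbf 1_U$. The matrix $\Omega=S^*(1+2\ii R')$ is unitary; write $\Omega=1+O$. By \eqref{small} and \eqref{pU},
\[|OP_y|^2\pl\sigma\fg^{-1/8}\quad(y\notin U),\qquad|OP_y|^2\lesssim\sigma\quad(y\in U),\qquad|O|^2\pl\fg^{1/4}.\]
As $O$ is normal, $|h^\flat O|=|Oh^\flat|\pl\fg^{-1/16}$ and $|fO|=|Of|\lesssim1$. Using \eqref{form} and $O+O^*=-O^*O$, we find
\[4(\Delta-\Delta')(f,h^\flat)=\tr F_f[O,h^\flat]\Omega^*+\tr fOh^\flat O^*-\tr fh^\flat O^*O ,\]
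and each term has size $\pl\fg^{-1/16}$. For the remaining part of $h$,
\[(\Delta'-\Delta)(f,\alpha'\mathbf 1_U)=-\sum_{u\in U}\sfd_uf_u\alpha'_u+\langle f,\sfc\,\alpha'\mathbf 1_U\rangle .\]
The last term has size $\pl\fg^{-1/16}$. Indeed, for the part $\alpha$ of $f$ we use Schur's test and \eqref{pU}, and the part $v$ contributes $O((\sigma|U|/\fg)^{1/2})\pl\fg^{-3/8}$. Finally, $\|v\|_\infty$, $\|v'\|_\infty$, $\bar f$ and $\bar h$ are all $O(\fg^{-1/2})$. So both $\sum_U\sfd_uf_u\alpha'_u$ and the sum in \eqref{star} equal $\sum_U\sfd_u\alpha_u\alpha'_u$ up to an error $\pl\fg^{-3/8}$. They cancel, and the claim follows.

Let $\widetilde\Delta$ be the final Laplacian plus the sums in \eqref{star} for all cleared cores. By Lemma \ref{lem:sum}, it differs from the original Laplacian by $\pl\fg^{-1/16}$. Suppose that $\widetilde\Delta f=\xi$, where $\xi$ vanishes on the closed sites. Then $f_u=\bar f$ at those sites, so the added sums do not contribute. Hence the final $X$ is the restriction of $\widetilde\Delta^{-1}$, and it differs from the restriction of the original $X$ by $\pl\fg^{-1/16}$. Also, $\sfd/\sigma$ has changed by $O(\delta)$ on the final active set.

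By \eqref{small} and Schur's test, the final $K$ differs from the compression of the original $K$ by $\pl\fg^{-1/16}$. Compression preserves (G3). Lemma \ref{lem:reset} now completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:cert}}\label{sec:msa}

\subsection{The construction}
Realize the true potential as $V_{xx}=B_x(1)$. Choose scales $\tau_0>\tau_1>\dots$ ending at $\tau_*$, whose relative decrements lie between $\fg^{-1/200}$ and $2\fg^{-1/200}$. Let $M_0=n/\tau_0$, and let $M_k$ be the first value of $M$ that is at least $M_{k-1}^\fa$. Then $M_k\le2M_{k-1}^\fa$ and $n\le M_1^\nu$. We write $\rho_k=M_k^4$.

Some active sites are marked as \emph{pending}. At scale $\tau$ we maintain three properties.
\begin{itemize}
\item At an inactive site, $H_{xx}$ has its true value.
\item At an active site that is not pending, $H_{xx}=\lambda\Psi_{xx}+B_x(\tau_0-\tau)$, and the later increments of $B_x$ have not been observed.
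\item A hopping block differs from the true one only if both of its sites are pending.
\end{itemize}
All flows use the true increments at sites that are not pending, and independent auxiliary increments at pending sites.

To begin, replace each irregular hopping block by $I_n$, mark its two sites as pending, and apply Lemma \ref{lem:init}. Pass from each scale to the next by a sweep. If a tile fails, undo its flow and mark all its active sites as pending. Then repeat the tile with new auxiliary noise until it succeeds. Thus every sweep ends in a good state.

At each scale $M_k$ with $k\ge1$ and $\tau\ge\tau_*^{1/2}$, we perform \emph{stage $k$} before the next sweep. Link two pending sites if their distance is at most $10\rho$. Apply Proposition \ref{prop:clear} to those linked components that are cores, choosing $\cW$ so that $H$ takes its true values on $\cC\times\cC$. Outside $\cC$, the preparation closes only sites that are not pending. Closing such a site uses its remaining variance $\tau-\tau_*$, so it receives its true value. If the changes for a core are undone, mark all active sites within distance $\rho$ of it as pending. The three properties are preserved.

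We check that the hypotheses persist. The total error satisfies
\[\fe\lesssim\sum\theta^{3/2}\lesssim\int_0^2\fg^{-1/400}\,\frac{\dd\tau}\tau\lesssim g^{-1/400}\log n,\]
which is at most $\fe_0/2$ by \eqref{hyp}. A path with $r$ edges meets at most $1+r/\rho_k$ of the sets closed near the different cores at stage $k$. So it contains at most $\sum_kM_k^2(1+r/\rho_k)\le3M^2+r/10$ inactive sites, which is (b). Condition (a) holds because irregular blocks are restored only between inactive sites. Finally, there are at most $M$ sweeps before scale $\tau$, so $\|H_{xx}\|\lesssim M$ at all active sites.

If no site is pending at scale $\tau_*$, then $H$ is the true operator, and (G1) and (b) give the conclusion of Proposition \ref{prop:cert}. It remains to show that this has probability tending to $1$.

\subsection{Resonances}
We use Wegner's estimate \cite{AW}. If the diagonal entries of a $k\times k$ Hermitian matrix have conditional densities at most $\sqrt n$, each given all other entries, then the expected number of eigenvalues in an interval of length $\ell$ is at most $\sqrt n\,k\ell$.

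Let $\mathcal R(k,x)$ be the following event, with $\zeta=\exp(-M_k^\nu)$. The \emph{true} operator, restricted to the cube of radius $200J\rho_k$ about $x$, has norm greater than $M_k$, or has an eigenvalue within $\zeta^{1/4}$ of $E$. By Wegner's estimate and Gaussian tail bounds, $\P(\mathcal R(k,x))\le\exp(-M_k^{\nu/2})$.

\begin{lemma}\label{lem:res}
If the replacement on $\cC$ at stage $k$ is resonant, then $\mathcal R(k,x)$ occurs for every $x\in\cC$.
\end{lemma}
\begin{proof}
We may assume the norm bound in the cube, so that $\|\cW\|\lesssim M$. Let $H'=H+\cW$ and $G'=(H'-E-Z)^{-1}$. Since $\cT=\cW-\cW G'_{\cC\cC}\cW$, we have $\Omega:=\|G'_{\cC\cC}\|\gtrsim\zeta^{-1}M^{-2}$. Choose a unit vector $\phi$ supported on $\cC$ such that $v=G'\phi$ has $\|v_\cC\|=\Omega$. By Ward's identity, $\|v_A\|^2\lesssim\Omega/\tau$.

Let $\mathcal K$ be the set of inactive sites joined to $\cC$ by a path all of whose edges touch an inactive site. By (b), it lies within distance $CM^2$ of $\cC$. Every inactive site within two steps of $\mathcal K$ belongs to $\mathcal K$. The true operator acts on $\psi=v\mathbf 1_{\mathcal K}$ in the same way as $H'$. Using $(H'-E-Z)v=\phi$ on $\mathcal K$ and on its active neighbors, we can express $(H'-E)\psi$ through $\phi$ and $v_A$ alone. Hence
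\[\|(H'-E)\psi\|\lesssim1+M(\Omega/\tau)^{1/2},\qquad\|\psi\|\ge\Omega .\]
The ratio is at most $\zeta^{1/4}$. If $G'$ does not exist, take $v$ in the kernel and $\phi=0$. Then $v_A=0$ and $v_\cC\ne0$, and the same argument applies.
\end{proof}

\subsection{Pending sites disappear}
We record the causes of pending marks as \emph{labels}, each with a position. The \emph{static} labels are the irregular hopping blocks and the events $\mathcal R(k,x)$. The \emph{dynamic} labels are the failure of the first attempt at a given tile in a given sweep, and the failure of a preparation at a given stage for a core with a given first site. Labels of \emph{period $k$} are those arising after stage $k-1$, up to and including stage $k$. The irregular blocks form period $0$, and the start of the construction counts as stage $0$.

Fix a large constant $P$. If $W_0$ is large, every label at scale $M$ has probability at most $q:=M^{-2P}$. For dynamic labels, this bound holds conditionally on the past. Static labels with disjoint supports are independent. By successive conditioning and the Cauchy--Schwarz inequality, a family of distinct labels, whose static members have disjoint supports, occurs with probability at most $\prod q^{1/2}$.

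Put $r_k=M_k^5$. We claim that if $x$ is pending just after stage $k\ge1$, then one of the following holds.
\begin{itemize}
\item[(I)] A label of period $k$ occurs within distance $200J\rho_k$ of $x$.
\item[(II)] There are $J$ sites within distance $100J\rho_k$ of $x$, at mutual distances greater than $2r_{k-1}$, all of which were pending just after stage $k-1$.
\end{itemize}
Indeed, suppose that (I) fails. By Lemma \ref{lem:res}, $x$ was then pending before stage $k$, and its component was not a core. Also, every site of this component within distance $100J\rho_k$ of $x$ was pending after stage $k-1$. If the diameter exceeds $100J\rho_k$, follow a linked chain away from $x$. It meets $J$ annuli of width $10\rho_k$ separated by gaps of the same width, and this gives (II). Otherwise the component has more than $M_k^\nu>J(5r_{k-1})^d$ sites, and a greedy choice gives (II).

Iterating this alternative, a site pending after stage $k$ has a \emph{witness}: a family of labels, all of which occur, supported within distance $r_k$ of it. The $J$ branches in (II) are supported in disjoint cubes, so the product bound applies to each witness. Let $\pi_k$ be the supremum over $x$ of the sum of $\prod q^{1/2}$ over all possible witnesses. Then
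\[\pi_0\le2dM_0^{-P},\qquad\pi_k\le M_k^{5d+1}M_{k-1}^{-P}+\big((3r_k)^d\pi_{k-1}\big)^J .\]
Since $J=4\fa$ and $M_k\le2M_{k-1}^\fa$, induction gives $\pi_k\le M_k^{-30d\fa}$ for large $P$.

The last stage $k$ has $M_k\gtrsim\tau_*^{-1/2\fa}$. So the probability that some site is pending after it is at most $L^d\pi_k\lesssim n^{5d}\tau_*^{10d}$. The probability that some tile fails later is at most $L^d(n/\tau_*)M_k^{-2P}$. Both tend to zero as $\tau_*\to0$. This proves Proposition \ref{prop:cert}.\qed

\section{Proof of Theorem \ref{thm:ac}}\label{sec:ac}

In this section $H$ is the true operator, $G(z)=(H-z)^{-1}$, and constants may depend on $n$.

\subsection{Positivity of the boundary value}
Fix $E\in I_\kappa$, and work on the torus of Proposition \ref{prop:cert}. Let $\Pi$ be the spectral projection of $H$ onto $[E-\varepsilon\tau_*,E+\varepsilon\tau_*]$, where $\varepsilon$ is a small constant. By Wegner's estimate, $\operatorname{rank}\Pi\le C\varepsilon\tau_*L^d$ with probability at least $3/4$. The operator $\widetilde H=H+2\varepsilon\tau_*\Pi$ has no spectrum within distance $\varepsilon\tau_*$ of $E$. Put
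\[\widetilde G_0=(\widetilde H-E)^{-1},\qquad\widetilde G=(\widetilde H-E-Z)^{-1}.\]
The second inverse exists, since a kernel vector would vanish on $A$ and so be an eigenvector of $\widetilde H$ at $E$.

The contractions $\eta^{1/2}\widehat G\eta^{1/2}$ and $\eta^{1/2}\widetilde G\eta^{1/2}$ differ by a matrix of trace norm at most $2\operatorname{rank}\Pi$. So for small $\varepsilon$, at least $L^d/4$ active sites satisfy $\im\tr\widetilde G_{xx}\ge c$. On the other hand, $\widetilde G=\widetilde G_0+\widetilde G_0Z\widetilde G$ and $\|Z\widetilde G\eta^{1/2}\|\lesssim\tau_*^{1/2}$. Therefore
\[\im\tr\widetilde G_{xx}=|P_x\widetilde G\eta^{1/2}|^2\lesssim\tau_*|P_x\widetilde G_0|^2\lesssim\varepsilon^{-2}\im\tr G_{xx}(E+\ii\tau_*).\]
By translation invariance, there is a constant $c'>0$ such that, for all small $\tau_*$,
\begin{equation}\label{pos}
\P\big(\im\tr G_{00}(E+\ii\tau_*)\ge c'\big)\ge c'.
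\end{equation}
Couple the torus and $\Z^d$ inside the cube of radius $L/3$. With probability tending to $1$, the hopping there has norm at most $\log L$. The Combes--Thomas estimate \cite{AW} then shows that the two values of $G_{00}(E+\ii\tau_*)$ differ by $o(1)$. So \eqref{pos} holds on $\Z^d$, with a smaller $c'$.

From now on we work on $\Z^d$, and $i,j$ denote standard basis vectors. For almost every $E$, the limits $G_{ij}=G_{ij}(E+\ii0)$ exist almost surely. By \eqref{pos} and ergodicity, for almost every $E\in I_\kappa$ there is almost surely some $j$ with $\im G_{jj}>0$.

\subsection{Purity}
We follow \cite{JL}. Call $i$ and $j$ adjacent if $H_{ij}\ne0$. This graph is almost surely connected. For adjacent $i,j$, the function $G_{ij}(z)$ is a nonzero function of bounded type, so its boundary value is nonzero for almost every $E$.

Fix such an $E$, and suppose that $\im G_{jj}>0$, $\im G_{ii}=0$ and $G_{ij}\ne0$. Positivity of $\im G$ forces $G_{ji}=\overline{G_{ij}}$. If we add $t\ne0$ to the entry $H_{jj}$, the rank-one formula changes $\im G_{ii}$ to
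\[\frac{t^2|G_{ij}|^2\im G_{jj}}{|1+tG_{jj}|^2}>0 .\]
So, given all other entries, our supposition holds for at most one value of $H_{jj}$. It therefore has probability zero. By connectedness and Fubini's theorem, almost surely, for every $i$, the set
\[\mathcal S_i=\{E\in I_\kappa:G_{ii}(E+\ii0)\text{ exists, is finite, and has positive imaginary part}\}\]
has full Lebesgue measure in $I_\kappa$.

Let $\mu_i$ be the spectral measure of $i$. Its singular part is carried by the energies at which $\im G_{ii}(E+\ii0)=\infty$, so it gives no mass to $\mathcal S_i$. By the rank-one formula, $\mathcal S_i$ does not depend on $H_{ii}$. The spectral averaging identity $\int\mu_i(\cdot)\,\dd H_{ii}=\mathrm{Leb}(\cdot)$ \cite{AW} then gives $\mu_i(I_\kappa\setminus\mathcal S_i)=0$ almost surely. Hence every $\mu_i$ is absolutely continuous on $I_\kappa$, with density $\pi^{-1}\im G_{ii}(E+\ii0)>0$ almost everywhere. This proves Theorem \ref{thm:ac}.\qed

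\end{document}
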